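\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prob}{RH problem}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Painlev\'e transcendents in non-integrable defocusing mKdV equations with large initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the long-time behavior of
\[
q_t-f(q)_x+q_{xxx}=0,\qquad q(x,0)=q_0(x),
\]
where $f$ is defocusing and $f(q)=2q^3+\cO(q^7)$, for example $f(q)=2q^3+q^7$. Neither the data nor the deviation from the modified Korteweg-de Vries (mKdV) equation is assumed to be small. For every $q_0\in H^{2,1}(\R)$ we prove that the solution in the transition region $|x|<Ct^{1/3}$ is described, with a power-saving error, by the Ablowitz-Segur solution of the Painlev\'e II equation with parameter $\tanh\int q_0$. If $f(q)-2q^3$ vanishes to sufficiently high order at the origin, we also prove that every Schwartz solution converges to an exact mKdV solution, uniformly in $x$ and faster than a prescribed power of $t$. The Deift-Zhou asymptotics then hold on the whole line.

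\medskip
\noindent\textit{Keywords:} generalized KdV equation, Painlev\'e transcendents, universality, Riemann-Hilbert problem, long-time asymptotics.

\noindent\textit{Mathematics Subject Classification:} 35Q53; 35B40; 35Q15; 34M55; 37K55.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the Painlev\'e asymptotics of real solutions of the Cauchy problem
\begin{equation}\label{eq}
q_t-f(q)_x+q_{xxx}=0,\qquad q(x,0)=q_0(x)\in H^{2,1}(\R).
\end{equation}
Throughout, $f\in C^\infty(\R)$ is defocusing in the sense that
\begin{equation}\label{H1}
f'(q)\ge0,\qquad qf(q)\ge 3F(q),\qquad\text{where } F(q):=\int_0^qf(y)\,dy,
\end{equation}
and it satisfies
\begin{equation}\label{H2}
g(q):=f(q)-2q^3=\cO(q^7),\qquad q\to0 .
\end{equation}
All polynomials $2q^3+\sum_{n\ge3}c_nq^{2n+1}$ with $c_n\ge0$ are admissible. The choice $g=0$ gives the defocusing mKdV equation. In lattice and plasma models that equation comes from truncating a Taylor expansion, and the discarded terms in general destroy its integrability. By Kato \cite{Kato}, the problem \eqref{eq} is globally well-posed in $H^2(\R)$, and its flow preserves the Schwartz class.

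For $g=0$, Segur and Ablowitz \cite{SA} found that a Painlev\'e II transcendent governs the region $|x|\lesssim t^{1/3}$. Deift and Zhou \cite{DZ93} proved this, together with the asymptotics in all other regions, by steepest descent for a Riemann-Hilbert (RH) problem. Their result has been extended to all orders \cite{CL}, to weighted Sobolev data \cite{ChenLiu} and to the mKdV hierarchy \cite{HZ}. Wang, Xu and Fan \cite{WXF} studied the transition region for the boundary conditions $q\to\pm1$, and their paper is our starting point. Step-like and finite-genus backgrounds are treated in \cite{FWZ,FLY}. All these works rely on the linear time evolution of the scattering data.

Without integrability, the available results require smallness. Painlev\'e asymptotics for small data were obtained by PDE methods in \cite{HN,GPR,HG}, and \cite{HG} allows short-range perturbations of the nonlinearity. For the defocusing nonlinear Schr\"odinger (NLS) equation, Deift and Zhou \cite{DZ02} showed that the integrable asymptotics survive a higher-order perturbation whose coupling constant is small in terms of the data. For large data, linear scattering is known for defocusing powers of degree at least five \cite{Dodson,FLPV}, where there is no cubic term and no Painlev\'e transcendent.

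This leaves a basic question. Are the Painlev\'e asymptotics of large solutions a consequence of integrability, or are they universal, as Dubrovin \cite{Dub} proposed for the transcendents of the small dispersion limit?

We prove that they are universal in the class \eqref{H1}--\eqref{H2}. For $|\kappa|<1$ let $u_\kappa$ be the Ablowitz-Segur solution,
\begin{equation}\label{PII}
u_\kappa''(s)=su_\kappa(s)+2u_\kappa(s)^3,\qquad u_\kappa(s)\sim\kappa\,\mathrm{Ai}(s),\quad s\to+\infty .
\end{equation}
Theorem \ref{th1} states that every solution of \eqref{eq} satisfies
\begin{equation}\label{main}
q(x,t)=\frac{1}{(3t)^{1/3}}\,u_\kappa\Big(\frac{x}{(3t)^{1/3}}\Big)+\cO\big(t^{-1/3-\tau}\big),\qquad \kappa=\tanh\int_\R q_0\,dx,
\end{equation}
for $x\ge-C_0(3t)^{1/3}$, where $C_0>0$ is arbitrary and $\tau>0$ is an absolute constant. Thus even the parameter of the transcendent is independent of $f$. Theorem \ref{th2} concerns Schwartz data and perturbations $g$ that vanish to high order at $0$. It gives an exact mKdV solution $\tilde q$ with $\|q(t)-\tilde q(t)\|_{L^\infty}=\cO(t^{-m})$, and hence the asymptotics on the whole line. This is an mKdV counterpart of \cite{DZ02} with no small parameter. We know of no earlier result of either kind for large decaying solutions of a non-integrable equation \eqref{eq}.

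There are three difficulties. Firstly, no decay is known at the outset. We obtain it from Tao's monotonicity formula \cite{Tao}, localized on a variable scale in the spirit of Dodson \cite{Dodson}.

Secondly, the transition region is determined by the scattering data near $k=0$. At that point the Jost functions are exponentials of $\Theta=\int_{-\infty}^xq$, and the conserved norms do not control $\Theta$. Our key observation is that the interaction of the density $\cosh2\Theta$ with the energy density is coercive, and that it absorbs the effect of $g$ (Proposition \ref{key}).

Thirdly, the result on the whole line needs a rate of decay. This comes from a pseudo-conformal identity, which plays the role of the one found by Ginibre and Velo \cite{GV} for the NLS equation.

The paper is arranged as follows. Section \ref{s2} contains the a priori estimates. In Section \ref{s3} we set up the scattering transform for a forced mKdV equation and the associated RH problem. Section \ref{s4} treats the transition region and ends with Theorem \ref{th1}. Section \ref{s5} treats the whole line and ends with Theorem \ref{th2}.

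\begin{remark}
Non-zero backgrounds at an inflection point of the flux are included. Suppose that $q_0-q_*\in H^{2,1}(\R)$ and $f(q_*+v)=f(q_*)+cv+\tilde f(v)$, where $\tilde f$ satisfies \eqref{H1} and $\tilde f(v)=2\gamma^2v^3+\cO(v^7)$, $\gamma>0$. Then \eqref{main} applies to $\gamma(q(x-ct,t)-q_*)$, and it describes the region $|x/t+c|\,t^{2/3}<C$.

We do not treat backgrounds with $f''(q_*)\ne0$, such as that of \cite{WXF}, which carry arbitrarily small solitons. Nor do we reach $f(q)=2q^3+q^5$, because the coercive term in Proposition \ref{key} is of degree six. The exponents below are not optimized.
\end{remark}

\paragraph{Notations.}
\begin{itemize}
\item $\langle x\rangle=\sqrt{1+x^2}$, and $H^{m,n}(\R)$ has the norm $\|q\|_{H^m}+\|\langle x\rangle^nq\|_{L^2}$.
\item $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, $x_\pm=\max(\pm x,0)$ and $\alpha=\int_\R q_0\,dx$.
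\item In Sections \ref{s2} and \ref{s4}, the constants in $\lesssim$ and $\asymp$ depend only on $f$, $C_0$ and an upper bound for $\|q_0\|_{H^{1,1}}$. Further dependence is shown by a subscript. We take $q_0$ to be a Schwartz function, and remove this restriction in the proof of Theorem \ref{th1}.
\end{itemize}

\section{A Priori Estimates}\label{s2}

\subsection{Local conservation laws}

Put
\[
\rho=q^2,\quad j=3q_x^2+2qf-2F,\quad h=q_x^2+2F,\quad J=3q_{xx}^2+4f'q_x^2+f^2 .
\]
Differentiation gives
\begin{equation}\label{cons}
\rho_t+\rho_{xxx}=j_x,\qquad h_t+h_{xxx}=J_x .
\end{equation}
Since $F\ge0$, it follows that $\|q(t)\|_{H^1}+\|q(t)\|_{L^\infty}\lesssim1$. On the bounded range of $q$, \eqref{H1} and \eqref{H2} imply
\begin{equation}\label{comp}
F\asymp qf\asymp q^4,\quad 0\le f'\lesssim q^2,\quad |g|\lesssim|q|^7,\quad j\ge2h,\quad J\ge3q_{xx}^2 .
\end{equation}
We also use
\[
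\Theta(x,t)=\int_{-\infty}^xq(y,t)\,dy,\qquad \beta=\cosh2\Theta .
\]
We have $\Theta_t=f-q_{xx}$ and $(e^{\pm2\Theta})_{xxx}=(\pm2q_{xx}+12qq_x\pm8q^3)e^{\pm2\Theta}$. Therefore
\begin{equation}\label{beta}
\beta_t+\beta_{xxx}=(6q^2\beta)_x+2g\sinh2\Theta .
\end{equation}
For $g=0$ this is the classical conservation law for the squared eigenfunctions at $k=0$.

\subsection{Decay of the amplitude}

\begin{proposition}\label{decay}
For $0<\delta\le1$, the set $B_\delta=\{t\ge0:\|q(t)\|_{L^\infty}>\delta\}$ is covered by $\cO(\delta^{-54})$ intervals of unit length. In particular,
\[
\lim_{t\to\infty}\|q(t)\|_{L^\infty}=0,\qquad \int_0^\infty\|q(t)\|_{L^\infty}^{55}\,dt\lesssim1 .
\]
\end{proposition}

\begin{proof}
For a Lipschitz function $R(t)\ge1$ let $K(z)=(2R)^{-1}e^{-|z|/R}$, and set
\[
\langle u,v\rangle=\iint K(x-y)u(x)v(y)\,dx\,dy,\qquad
I=\iint\Big(\int_0^{x-y}K(z)\,dz\Big)\rho(x)h(y)\,dx\,dy .
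\]
Then $|I|\lesssim1$. When we insert \eqref{cons}, the third derivatives cancel, and for almost every $t$
\begin{equation}\label{Idot}
\dot I=\langle\rho,J\rangle-\langle j,h\rangle-\dot R\iint\tilde K(x-y)\rho(x)h(y)\,dx\,dy,\qquad \tilde K(z)=\frac zRK(z).
\end{equation}

\textbf{Step 1: The main term.} Let $b=qf$, $\omega=q_{xx}-\frac47f$ and $\sigma=q_x^2+\frac47b$. Then
\[
J=3\omega^2+\tfrac47f'q_x^2+\tfrac1{49}f^2+\tfrac{24}7F_{xx},\qquad q\omega=\tfrac12\rho_{xx}-\sigma .
\]
Let $W=\iint K(x-y)\big(q(x)\omega(y)-q(y)\omega(x)\big)^2dx\,dy$. The Fourier transform of $K$ is positive, so $\langle\rho_{xx},\rho_{xx}\rangle\ge0$ and
\[
\langle\rho,\omega^2\rangle=\tfrac12W+\langle q\omega,q\omega\rangle\ge\tfrac12W+\langle\sigma,\sigma\rangle-\langle\rho_{xx},\sigma\rangle .
\]
Since $0\le F\le b/3$, we also have
\begin{align*}
3\langle\sigma,\sigma\rangle-\langle j,h\rangle
&=\langle q_x^2,\tfrac{10}7b-4F\rangle+\langle b-2F,b-2F\rangle-\tfrac1{49}\langle b,b\rangle\\
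&\ge\tfrac2{21}\langle q_x^2,b\rangle+\big(\tfrac19-\tfrac1{49}\big)\langle b,b\rangle\ge c\langle q^4,h\rangle .
\end{align*}
Consequently,
\[
\langle\rho,J\rangle-\langle j,h\rangle\ge\tfrac32W+\tfrac1{49}\langle\rho,f^2\rangle+c\langle q^4,h\rangle-\langle\rho_{xx},3\sigma-\tfrac{24}7F\rangle .
\]
Here $0\le3\sigma-\frac{24}7F\lesssim h$, and $K*\rho_{xx}=R^{-2}(K*\rho-\rho)\le R^{-2}(K*q^4)^{1/2}$. Hence the last pairing is at most $CR^{-2}\langle q^4,h\rangle^{1/2}$, and
\begin{equation}\label{step1}
\langle\rho,J\rangle-\langle j,h\rangle\ge\tfrac32W+\tfrac1{49}\langle\rho,f^2\rangle-CR^{-4}.
\end{equation}

\textbf{Step 2: The change of scale.} In the last integral of \eqref{Idot} write
\[
h=\tfrac12\rho_{xx}-q\omega+(2F-\tfrac47b).
\]
As $\tilde K$ is odd, the first term contributes zero, and the second contributes
\[
-\tfrac12\iint\tilde K(x-y)\,q(x)q(y)\big(q(x)\omega(y)-q(y)\omega(x)\big)\,dx\,dy .
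\]
We have $\tilde K^2/K\lesssim R^{-1}$ and $|2F-\frac47b|\lesssim|q||f|$. By the Cauchy-Schwarz inequality, the whole integral is $\cO\big(R^{-1/2}(W+\langle\rho,f^2\rangle)^{1/2}\big)$. Together with \eqref{step1}, this gives
\begin{equation}\label{mor}
\dot I\ge c\langle\rho,f^2\rangle-C\big(R^{-4}+\dot R^2/R\big).
\end{equation}

\textbf{Step 3: Counting.} Let $t_1,\dots,t_n\in B_\delta$ have mutual distances at least $1$. The function $q$ is bounded in $H^1$ and $q_t$ is bounded in $H^{-2}$, so
\[
|q(x,t)-q(x',t')|\lesssim|x-x'|^{1/2}+|t-t'|^{1/6}.
\]
Thus for $t\in[t_i,t_i+c\delta^6]$ we have $|q|\ge\delta/2$ on an interval of length $c\delta^2$, and $\langle\rho,f^2\rangle\gtrsim\delta^{12}/R$. For $R_0\ge1$ choose
\[
R(t)=\big(R_0^{5/2}+\min_i|t-t_i|\big)^{2/5}.
\]
Then $\dot R^2/R=\frac4{25}R^{-4}$ and $\int_0^\infty R^{-4}dt\lesssim nR_0^{-3/2}$. Integrating \eqref{mor}, we obtain
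\[
n\big(c\delta^{18}R_0^{-1}-CR_0^{-3/2}\big)\lesssim1 .
\]
If $R_0$ is a large multiple of $\delta^{-36}$, this gives $n\lesssim\delta^{-54}$.
\end{proof}

\subsection{Bounds in the transition region}

For $\lambda\ge1$ define
\begin{equation}\label{scale}
p(x,t)=\lambda q(\lambda x,\lambda^3t).
\end{equation}
This function solves \eqref{eq} with the flux $f_\lambda(p)=\lambda^3f(p/\lambda)$, for which \eqref{comp} holds uniformly in $\lambda$. Whenever we work with $p$, the symbols $j,h,J,\Theta$ denote the quantities formed from $p$ and $f_\lambda$. Note that $\int x^2p(x,0)^2dx\lesssim\lambda^{-1}$.

The next lemma combines Kato's smoothing identity \cite{Kato} with absorption by the term $p^4$, as in the Keller-Osserman estimate \cite{Keller}.

\begin{lemma}\label{front}
Let $A\ge1$, $L\ge1$ and $0\le t\le1$. Uniformly in $\lambda\ge1$,
\begin{align}
\int_L^\infty p(x,t)^2dx+\int_0^1\!\!\int_L^\infty h\,dx\,dt'+|\Theta(L,t)-\alpha|^2&\lesssim_Ae^{-AL}+\lambda^{-1},\label{F1}\\
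t\int_L^\infty h(x,t)\,dx+\int_0^1t'\!\int_L^{L+1}p_{xx}^2\,dx\,dt'&\lesssim_Ae^{-AL}+\lambda^{-1}\qquad(L\ge2),\label{F2}\\
t\,\|p(t)\|_{H^1(-L,\infty)}&\lesssim L^{3/2}.\label{F3}
\end{align}
\end{lemma}

\begin{proof}
For a weight $\phi(x,t)$, \eqref{cons} gives
\begin{equation}\label{kato}
\frac d{dt}\int\phi p^2+\int\phi_xj=\int(\phi_t+\phi_{xxx})p^2,\qquad
\frac d{dt}\int\phi h+\int\phi_xJ=\int(\phi_t+\phi_{xxx})h .
\end{equation}

Take $\phi=0$ for $x\le0$ and $\phi'=(e^{-Ax}+\lambda^{-1})^{-1}\tanh^5x$ for $x>0$. On $(0,1]$ we have
\[
\phi'''p^2\le\phi'h+C(\phi''')^2/\phi'\le\phi'h+C_A,
\]
and on $[1,\infty)$ we have $|\phi'''|\lesssim_A\phi'\lesssim_A\phi$. Since $j\ge2h$,
\[
\frac d{dt}\int\phi p^2+\int\phi'h\lesssim_A1+\int\phi p^2 .
\]
Initially $\int\phi p^2\lesssim1$, because $\phi\le\lambda x^2$. Gronwall's inequality now bounds the first two terms in \eqref{F1}.

For the third term, let $\theta\ge0$ be a bump function on $[L,L+1]$ with integral one. Then $|\Theta(L,t)-\int\theta\Theta|\le\|p(t)\|_{L^2(L,L+1)}$. At $t=0$ we have $|\int\theta\Theta-\alpha|\lesssim\lambda^{-1/2}$. Moreover,
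\[
\int_0^1\Big|\frac d{dt}\int\theta\Theta\Big|dt=\int_0^1\Big|\int(\theta f_\lambda(p)-\theta''p)\Big|dt\lesssim\Big(\int_0^1\!\!\int_L^\infty h\Big)^{3/4}+\sup_{t\le1}\|p(t)\|_{L^2(L,\infty)} .
\]
This proves \eqref{F1}.

For \eqref{F2}, use the second identity in \eqref{kato} with $\phi=t\theta_1(x-L)$ and apply \eqref{F1}. Here $\theta_1$ is smooth and nondecreasing, equals $0$ on $(-\infty,-1]$ and $1$ on $[2,\infty)$, and has $\theta_1'>0$ on $[0,1]$.

For \eqref{F3}, fix $t_1\in(0,1]$, put $V=2(L+2)/t_1$, and take $\phi=\int_0^{(x+Vt)_+}\tanh^5y\,dy$ for $0\le t\le t_1$. Consider the right side of the first identity in \eqref{kato}. The region $x\ge1$ contributes $\cO(V)$ by \eqref{F1}. The region $-Vt<x<1$ contributes at most
\[
\int\phi_xh+C\int_{-Vt}^1\big(V^2\phi_x+\phi_{xxx}^2/\phi_x\big)dx\le\int\phi_xh+CV^2L .
\]
For $t\ge t_1/2$ and $x\ge-L-1$ we have $\phi,\phi_x\gtrsim1$. Hence
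\[
\int_{-L}^\infty p(x,t_1)^2dx+\int_{t_1/2}^{t_1}\int_{-L-1}^\infty h\,dx\,dt\lesssim L^3/t_1 .
\]
The second identity with $\phi=(t-t_1/2)\theta_1(x+L)$ then yields $\int_{-L}^\infty h(x,t_1)\,dx\lesssim L^3/t_1^2$.
\end{proof}

\subsection{An exponential density}

We return to the unscaled solution $q$ and prove the main estimate of the paper.

\begin{proposition}\label{key}
Let $\lambda$ be sufficiently large and $\ell=\lambda^{27/28}$. Then
\[
\int_{-\infty}^\ell e^{x/\lambda}\sinh^2\Theta(x,t)\,dx\lesssim\ell,\qquad 0\le t\le\ell^3 .
\]
\end{proposition}

\begin{proof}
Fix a smooth function $0\le\zeta\le1$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Set
\[
\chi(x)=e^{x/\lambda}\zeta(x/\ell)^2,\qquad \cE(x,t)=1+\int_x^\infty h\,dy,\qquad Y(t)=\int\chi\,(\beta-1)\,\cE\,dx .
\]
Since $\cE\asymp1$ and $\beta-1=2\sinh^2\Theta$, we must prove $Y\lesssim\ell$. At $t=0$ this follows from $|\Theta|\lesssim1$ and Hardy's inequality $\int_{-\infty}^0\Theta(x,0)^2dx\le4\|xq_0\|_{L^2}^2$.

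By \eqref{F1} with $\ell$ in place of $\lambda$, for $t\le\ell^3$ we have on the interval $[\ell,2\ell]$
\begin{equation}\label{cut}
\beta\lesssim1,\qquad\int_\ell^{2\ell}q^2dx\lesssim\ell^{-1},\qquad|\chi^{(n)}|\lesssim\ell^{-n}\ \ (n\le3),\qquad\chi'^2/\chi\lesssim\ell^{-2}.
\end{equation}
From \eqref{cons}, $\cE_t+\cE_{xxx}=-J$. Combining this with \eqref{beta} and integrating by parts, we find
\begin{align*}
\dot Y={}&\int(\beta-1)\big(\chi'''\cE-3\chi''h-3\chi'h_x-\chi J\big)\\
&+6\int\beta q^2(\chi h-\chi'\cE)+2\int\chi\cE g\sinh2\Theta .
\end{align*}
Insert $h_x=2q_xq_{xx}+2fq_x$ and use the three pointwise inequalities
\begin{gather*}
-3\chi q_{xx}^2-6\chi'q_xq_{xx}\le3q_x^2\chi'^2/\chi,\qquad
6|\chi'fq_x|\le\tfrac12\chi q^2q_x^2+Cq^4\chi'^2/\chi,\\
-(\beta-1)(4f'q_x^2+f^2)\le-\beta(4f'q_x^2+f^2)+Cq^2h .
\end{gather*}
For $x\le\ell$ we have $\chi'^2/\chi=\chi''=\lambda^{-2}\chi$. There the term $3q_x^2\chi'^2/\chi$ is absorbed by $-3\chi''h$, and for large $\lambda$ the term $Cq^4\chi'^2/\chi$ is at most $\chi'q^2$. On $[\ell,2\ell]$, all remaining terms that contain a derivative of $\chi$ contribute $\cO(\ell^{-2})$, by \eqref{cut}. Therefore
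\begin{equation}\label{Ydot}
\dot Y\le\lambda^{-3}Y+C\ell^{-2}+C\int\chi q^2h-\int\chi\beta\mathcal D-\frac5\lambda\int_{-\infty}^\ell\chi\beta q^2,
\end{equation}
where
\[
\mathcal D=4f'q_x^2+f^2-6q^2h-\tfrac12q^2q_x^2-C|g|=\big(\tfrac{35}2q^2+\cO(q^6)\big)q_x^2-2q^6+\cO(|q|^7).
\]
Fix $\delta_0\in(0,1)$ so small that $\mathcal D\ge17q^2q_x^2-\frac52q^6$ whenever $|q|\le\delta_0$.

\textbf{Case 1: $t\notin B_{\delta_0}$.} Since $(\sinh2\Theta)_x=2q\beta$ and $|\sinh2\Theta|\le\beta$,
\[
\int\chi\beta q^6=-\frac12\int(5\chi q^4q_x+\chi'q^5)\sinh2\Theta\le\int\chi\beta\Big(\frac12q^6+\frac{25}8q^2q_x^2\Big)+\frac12\int|\chi'|\beta|q|^5 .
\]
Using \eqref{cut} again, we deduce
\[
\frac52\int\chi\beta q^6\le\frac{125}8\int\chi\beta q^2q_x^2+\frac5{2\lambda}\int_{-\infty}^\ell\chi\beta q^2+C\ell^{-2}.
\]
Because $\frac{125}8<17$, the sum of the last two terms in \eqref{Ydot} is at most $C\ell^{-2}$.

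\textbf{Case 2: $t\in B_{\delta_0}$.} From $|\beta_x|\lesssim\beta$ we get $\beta(x)\lesssim\int_{x-1}^x\beta$. With \eqref{cut} this gives $\|\chi\beta\|_{L^\infty}\lesssim1+Y$. Since $\|\mathcal D\|_{L^1}\lesssim1$, it follows that $|\int\chi\beta\mathcal D|\lesssim1+Y$.

The set $B_{\delta_0}$ has measure $\cO(1)$ by Proposition \ref{decay}, and $\ell^3\lambda^{-3}\le1$. Gronwall's inequality therefore gives
\[
Y(t)\lesssim\ell+\int_0^{\ell^3}\!\!\int\chi q^2h\,dx\,dt' .
\]
The first identity in \eqref{kato}, applied to $q$ with $\phi=\arctan e^{x/\lambda}$, shows that $\int_0^{\ell^3}\!\int\chi h\lesssim\lambda$. Splitting the time integral into $B_\delta$ and its complement, we obtain
\[
\int_0^{\ell^3}\!\!\int\chi q^2h\,dx\,dt'\lesssim\delta^{-54}+\delta^2\lambda .
\]
For $\delta=\lambda^{-1/56}$ the right side equals $2\ell$.
\end{proof}

\section{Scattering Transform and the RH Problem}\label{s3}

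In this section $p(x,t)$ is any real function that is smooth in $t$ with values in the Schwartz class. We regard it as a solution of the forced mKdV equation
\begin{equation}\label{forced}
p_t-6p^2p_x+p_{xxx}=\cF .
\end{equation}

\subsection{Jost functions}

The Lax matrices of the mKdV equation are $X=ik\sigma_3+p\sigma_1$ and
\[
T=(4ik^3+2ikp^2)\sigma_3+(4k^2p+2p^3-p_{xx})\sigma_1-2ikp_x\sigma_3\sigma_1 .
\]
They satisfy $X_t-T_x+[X,T]=\cF\sigma_1$. For $\im k\ge0$, let $\psi$ and $\varphi$ be the solutions of $\Phi_x=X\Phi$ with
\[
\psi\sim(0,e^{-ikx})^{\mathrm T}\ \ (x\to-\infty),\qquad\varphi\sim(e^{ikx},0)^{\mathrm T}\ \ (x\to+\infty).
\]
Directly from the equation,
\begin{equation}\label{sq}
(\psi_1^2)_x=2ik\psi_1^2+2p\psi_1\psi_2,\quad(\psi_2^2)_x=-2ik\psi_2^2+2p\psi_1\psi_2,\quad(\psi_1\psi_2)_x=p(\psi_1^2+\psi_2^2).
\end{equation}

\begin{lemma}\label{jost}
Let $\eta=\im k>0$. Then $w:=\psi_1/\psi_2$ satisfies $|w|<1$, and
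\begin{gather}
|\psi_2|^2-|\psi_1|^2=2\eta\int_{-\infty}^x|\psi|^2,\qquad|\varphi_1|^2-|\varphi_2|^2\ge e^{-2\eta x},\label{J1}\\
\int_{-\infty}^y|\psi|^2\le\frac{e^{-2\eta(x-y)}}{2\eta}|\psi_2(x)|^2\ \ (y\le x),\qquad\big|\partial_x|\psi|^2\big|\le2(\eta+|p|)|\psi|^2.\label{J2}
\end{gather}
\end{lemma}

\begin{proof}
Every solution satisfies $(|\Phi_2|^2-|\Phi_1|^2)_x=2\eta|\Phi|^2$. In particular $e^{-2\eta x}(|\Phi_2|^2-|\Phi_1|^2)$ is nondecreasing. This gives all the assertions except the last, which follows from $X+X^*=-2\eta\sigma_3+2p\sigma_1$.
\end{proof}

For real $k$, define $a,b$ by $\psi\sim(be^{ikx},ae^{-ikx})^{\mathrm T}$ as $x\to+\infty$. Then $a=\det(\varphi,\psi)$ and $|a|^2-|b|^2=1$. The reflection coefficient is $r=b/a$, and $r(0)=\tanh\int p$. If $p$ has compact support, then $\psi,\varphi,a,b$ are entire in $k$.

\subsection{Time evolution of the scattering data}

The following formulas are the usual basis of perturbation theory for the scattering transform; compare \cite{DZ02}.

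\begin{lemma}\label{evol}
For $\im k>0$,
\begin{equation}\label{wt}
\begin{split}
w_t-8ik^3w={}&(4k^2p+2p^3-p_{xx})(1-w^2)-2ikp_x(1+w^2)+4ikp^2w\\
&+\psi_2^{-2}\int_{-\infty}^x\cF(\psi_2^2-\psi_1^2)\,dy .
\end{split}
\end{equation}
If $p$ has compact support in $x$, locally uniformly in $t$, then for $\im k\ge0$
\begin{equation}\label{rt}
a_t=\int_\R\cF(\varphi_1\psi_1-\varphi_2\psi_2)\,dx,\qquad r_t-8ik^3r=a^{-2}\int_\R\cF(\psi_2^2-\psi_1^2)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
The vector $\Xi=\psi_t-T\psi-4ik^3\psi$ satisfies $\Xi_x=X\Xi+\cF\sigma_1\psi$, and $e^{ikx}\Xi\to0$ as $x\to-\infty$. Hence
\[
\partial_x\det(\Xi,\psi)=\cF(\psi_2^2-\psi_1^2),\qquad\partial_x\det(\varphi,\Xi)=\cF(\varphi_1\psi_1-\varphi_2\psi_2).
\]
Since $\det(\Xi,\psi)=\psi_2^2(w_t-T_{12}-2T_{11}w+T_{21}w^2)$, we get \eqref{wt}. To the right of the support of $p$ we have $\Xi=((b_t-8ik^3b)e^{ikx},a_te^{-ikx})^{\mathrm T}$, which gives \eqref{rt}.
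\end{proof}

\subsection{A basic RH problem}

Let $\Sigma=(\R+i)\cup(\R-i)$, with both lines oriented from left to right.

\begin{prob}\label{rhp}
Given $x\in\R$ and a function $r$ on $\R+i$, find a matrix $M(k)=M(k;x)$ such that
\begin{itemize}
\item $M$ is analytic in $\mathbb C\setminus\Sigma$, with continuous boundary values on $\Sigma$;
\item $M_+=M_-V$ on $\Sigma$, where
\[
V=\begin{pmatrix}1&r(k)e^{2ikx}\\0&1\end{pmatrix}\ \text{on }\R+i,\qquad
V=\begin{pmatrix}1&0\\-r(-k)e^{-2ikx}&1\end{pmatrix}\ \text{on }\R-i;
\]
\item $M(k)=I+\cO(k^{-1})$ as $k\to\infty$.
\end{itemize}
\end{prob}

Fix a time and a point $x_*$. The truncated potential $p\,\mathbf 1_{x<x_*}$ has the reflection coefficient
\begin{equation}\label{rstar}
r_*(k)=w(x_*,k)e^{-2ikx_*},
\end{equation}
which is analytic for $\im k>0$. For $x\le x_*$, let $\Phi$ be the matrix solution of $\Phi_x=X\Phi$ with $\Phi(x_*)=e^{ikx_*\sigma_3}$. Define
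\[
M=\Phi e^{-ikx\sigma_3}\ \ (|\im k|<1),\qquad M=\Phi\begin{pmatrix}1&r_*\\0&1\end{pmatrix}e^{-ikx\sigma_3}\ \ (\im k>1),
\]
and $M(k)=\sigma_1M(-k)\sigma_1$ for $\im k<-1$. For $\im k>1$ the columns of $M$ are the normalized Jost functions $\varphi e^{-ikx}$ and $\psi e^{ikx}/a$ of the truncated potential. That potential is integrable and of bounded variation, so $M=I+\cO(k^{-1})$ by the usual Volterra estimates. Thus $M$ solves RH problem \ref{rhp} with $r=r_*$. The differential equation also gives
\begin{equation}\label{M0}
M(0)=\exp\Big(-\sigma_1\int_x^{x_*}p\Big),\qquad|M(k)|\le\exp\Big(2(x_*-x)+\int_x^{x_*}|p|\Big)\ \ (|\im k|<1).
\end{equation}

\section{Long-time Analysis in the Transition Region}\label{s4}

Let $\lambda$ be large and let $p$ be given by \eqref{scale}. It solves \eqref{forced} with $\cF=G_x$, where $G=\lambda^3g(p/\lambda)$. Our aim is to compare $p(\cdot,1/3)$ with $u_\kappa$. We put
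\[
\kappa=\tanh\alpha,\qquad\ell=\lambda^{27/28},\qquad\epsilon=\ell/\lambda=\lambda^{-1/28},\qquad t_0=\epsilon^3,\qquad L=\frac{\log\lambda}{1680}.
\]
Proposition \ref{key} controls the solution up to the time $t_0$. After that time the forcing is negligible.

\subsection{The scattering data at the time $t_0$}

\begin{lemma}\label{init}
For $\im k=1$ and $x\ge1$ we have $|w(x,t_0,k)-\kappa e^{2ikx}|\lesssim|k|\epsilon^{1/2}$.
\end{lemma}

\begin{proof}
Let $\Theta^0=\alpha\mathbf 1_{x>0}$ and $D=\Theta(\cdot,t_0)-\Theta^0$. Proposition \ref{key} gives $\int_{-\infty}^\epsilon e^y\sinh^2D\,dy\lesssim\epsilon$; on $(0,\epsilon)$ we use $\sinh^2D\lesssim1+\sinh^2\Theta$. For $y\ge\epsilon$, \eqref{F1} at the scale $\ell$ gives $|D(y)|\lesssim e^{-y/\epsilon}+\ell^{-1/2}$. Hence
\begin{equation}\label{D}
D(x)^2+\int_{-\infty}^xe^{2(y-x)}\sinh^2D(y)\,dy\lesssim\epsilon,\qquad x\ge1 .
\end{equation}

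We compare $\psi$ with the Jost function of the point mass of weight $\alpha$ at the origin,
\[
\psi^0=(0,e^{-ikx})^{\mathrm T}\ \ (x<0),\qquad\psi^0=(e^{ikx}\sinh\alpha,\ e^{-ikx}\cosh\alpha)^{\mathrm T}\ \ (x>0).
\]
The vector $\tilde\psi=e^{-\Theta\sigma_1}\psi$ solves $\tilde\psi_x=ik\sigma_3e^{2\Theta\sigma_1}\tilde\psi$. The vector $\tilde\psi^0=e^{-\Theta^0\sigma_1}\psi^0$ is continuous and solves the same equation with $\Theta^0$ in place of $\Theta$. Therefore
\[
\Delta:=\det(\tilde\psi,\tilde\psi^0)=\det(e^{-D\sigma_1}\psi,\psi^0)\quad\text{satisfies}\quad\Delta_x=2ik\,(\psi_1\psi_1^0+\psi_2\psi_2^0)\sinh D,
\]
and $\Delta(-\infty)=0$. Since $|\psi^0(y)|\lesssim e^y$, the Cauchy-Schwarz inequality, \eqref{J2} and \eqref{D} give
\[
|\Delta(x)|\lesssim|k|\epsilon^{1/2}e^x|\psi_2(x)|,\qquad x\ge1 .
\]
On the other hand, $\Delta(x)=\psi_2(x)e^{-ikx}\cosh\alpha\,\big(w-\kappa e^{2ikx}+\cO(|D(x)|)\big)$. The lemma follows.
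\end{proof}

\subsection{The reflection coefficient at the time $1/3$}

\begin{proposition}\label{refl}
There is a point $x_*\in[L,L+1]$ such that the function \eqref{rstar} at $t=1/3$ satisfies
\[
\int_{\R+i}\big|r_*(k)-\kappa e^{8ik^3/3}\big|\,\frac{|dk|}{|k|}\lesssim e^{2L}\epsilon^{1/6}.
\]
\end{proposition}

\begin{proof}
Apply \eqref{F1} and \eqref{F2} with $A=1680$, so that $e^{-AL}=\lambda^{-1}$. Since $(\lambda t_0)^{-1}\le\epsilon$, we find
\begin{equation}\label{right}
|p(x,t)|\lesssim\epsilon^{1/2},\qquad x\ge L,\ \ t_0\le t\le1 .
\end{equation}
We can also choose $x_*\in[L,L+1]$ such that
\begin{equation}\label{xstar}
\int_{t_0}^1(p^2+p_x^2+p_{xx}^2)(x_*,t)\,dt\lesssim\epsilon .
\end{equation}

Let $\im k=1$ and $t_0\le t\le1$. By \eqref{F3},
\[
|G(y,t)|\lesssim\lambda^{-4}|p(y,t)|^7\lesssim\lambda^{-4}t_0^{-7}(1+y_-)^{11}\le\lambda^{-3}(1+y_-)^{11}.
\]
After an integration by parts using \eqref{sq}, the last term in \eqref{wt} becomes
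\[
G(1-w^2)+2ik\psi_2^{-2}\int_{-\infty}^xG(\psi_1^2+\psi_2^2)\,dy .
\]
At $x=x_*$ this is $\cO(|k|\lambda^{-3})$, as one sees by applying \eqref{J2} on intervals of unit length. Note also that $|e^{8ik^3t}|=e^{8t(1-3(\re k)^2)}\le e^8$. We integrate \eqref{wt} at $x=x_*$ from $t_0$ to $1/3$, and use Lemma \ref{init}, \eqref{right} and \eqref{xstar}. Since $|e^{8ik^3(1/3-t_0)}-e^{8ik^3/3}|\lesssim t_0$, the result is
\begin{equation}\label{lowk}
\big|w(x_*,\tfrac13,k)-\kappa e^{2ikx_*+8ik^3/3}\big|\lesssim|k|^2\epsilon^{1/2}.
\end{equation}

For large $k$ we use a different bound. By \eqref{sq},
\[
2ik\,w=-p(1-w^2)+\psi_2^{-2}\int_{-\infty}^xp_y(\psi_2^2-\psi_1^2)\,dy .
\]
At $t=1/3$, \eqref{J2} and \eqref{F3} imply for $y\le x_*$ that
\[
|\psi(y)|^2\lesssim(1+y_-)^{3/2}e^{-2(x_*-y)}|\psi_2(x_*)|^2,\qquad\int_{y-1}^y|p_x|\,dx\lesssim(1+y_-)^{3/2}.
\]
Thus $|w(x_*,\frac13,k)|\lesssim|k|^{-1}$. Combining this with \eqref{lowk}, we obtain
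\[
\big|r_*(k)-\kappa e^{8ik^3/3}\big|\lesssim e^{2L}\min\big(|k|^2\epsilon^{1/2},|k|^{-1}\big).
\]
It remains to split the integral at $|k|=\epsilon^{-1/6}$.
\end{proof}

\subsection{Painlev\'e asymptotics}

\begin{theorem}\label{th1}
Let $f$ satisfy \eqref{H1} and \eqref{H2}, let $q_0\in H^{2,1}(\R)$ be real, and let $C_0>0$. Then the solution of \eqref{eq} satisfies
\[
\Big|q(x,t)-\frac{u_\kappa(s)}{(3t)^{1/3}}\Big|\le Ct^{-1/3-\tau},\qquad s=\frac x{(3t)^{1/3}}\ge-C_0,\quad t\ge1 .
\]
Here $u_\kappa$ is the Painlev\'e II transcendent \eqref{PII} with $\kappa=\tanh\int q_0$, and $\tau=1/3024$. The constant $C$ depends only on $f$, $C_0$ and an upper bound for $\|q_0\|_{H^{1,1}}$.
\end{theorem}

\begin{proof}
Suppose first that $q_0$ is a Schwartz function. Take $\lambda=(3t)^{1/3}$ and put $v=p(\cdot,1/3)-u_\kappa$. We must show that
\begin{equation}\label{goal}
|v(s)|\lesssim\lambda^{-1/1008},\qquad s\ge-C_0 .
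\end{equation}
By \eqref{F3} and Appendix \ref{app}, $\|v\|_{H^1(-C_0,\infty)}\lesssim1$, so we may assume that $\lambda$ is large. For $s\ge L$, \eqref{goal} follows from \eqref{right} and the superexponential decay of $u_\kappa$.

Let $-C_0\le s\le x_*$. Let $M$ be the solution of RH problem \ref{rhp} at $x=s$ constructed from $p(\cdot,1/3)$, and let $M^P$ be the model solution of Appendix \ref{app}, with jump matrix $V^P$. The error function $E=M(M^P)^{-1}$ is $I+\cO(k^{-1})$ at infinity, so
\[
E(0)=I+\frac1{2\pi i}\int_\Sigma\frac{E_+(k)-E_-(k)}k\,dk .
\]
On $\R+i$ we have $E_+-E_-=M_-(V(V^P)^{-1}-I)(M_-^P)^{-1}$. By \eqref{M0} and \eqref{F3}, $|M_-|\lesssim e^{2L+C\sqrt L}\lesssim e^{3L}$. The factors $e^{2iks}$ and $(M_-^P)^{-1}$ are bounded. The line $\R-i$ is handled by the symmetry $E(k)=\sigma_1E(-k)\sigma_1$. Hence Proposition \ref{refl} gives
\[
|E(0)-I|\lesssim e^{5L}\epsilon^{1/6}=\lambda^{-1/336}.
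\]
By \eqref{M0} and \eqref{MP0},
\[
E(0)=\exp\Big(\sigma_1\Big(\int_s^\infty u_\kappa\,dx-\int_s^{x_*}p(x,1/3)\,dx\Big)\Big).
\]
It follows that the integral of $v$ over any subinterval of $[-C_0,x_*]$ is $\cO(\lambda^{-1/336})$. Taking a subinterval of length $d$ that contains $s$, we find
\[
|v(s)|\lesssim d^{-1}\lambda^{-1/336}+d^{1/2}\|v'\|_{L^2(-C_0,\infty)} .
\]
The choice $d=\lambda^{-1/504}$ proves \eqref{goal}.

For general $q_0$, approximate by Schwartz functions in $H^{2,1}(\R)$. The constants remain bounded, the solutions at time $t$ converge in $H^2(\R)$, and the parameters $\kappa$ converge. The estimate therefore passes to the limit.
\end{proof}

\section{Long-time Analysis on the Whole Line}\label{s5}

In this section $q_0$ is a Schwartz function and $g(q)=\cO(q^N)$, where $N$ is a large integer. Constants may depend on $f$ and $q_0$, but exponents do not. We write $\mu(t)=\|q(t)\|_{L^\infty}$.

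\subsection{A pseudo-conformal identity}

\begin{proposition}\label{pc}
If $N\ge64$, then $\|q(t)\|_{H^2}\lesssim1$ and $\mu(t)\lesssim t^{-2/15}$ for $t\ge1$.
\end{proposition}

\begin{proof}
Let $h_2=q_{xx}^2+\frac53f'q_x^2+2q^6$. Integration by parts gives
\begin{equation}\label{h2}
\frac d{dt}\int h_2=\int\Big(-\tfrac1{12}f^{(4)}q_x^5+\big(\tfrac53f'f''-120q^3\big)q_x^3\Big).
\end{equation}
The right side vanishes if $g=0$. In general it is $\cO\big(\mu^{N-4}(1+\int h_2)\big)$, because $\|q_x\|_{L^\infty}^2\lesssim\|q_{xx}\|_{L^2}$. Proposition \ref{decay} and Gronwall's inequality give the $H^2$ bound. Next,
\[
\frac d{dt}\int x^2q^2=-2\int xj\lesssim\|xq\|_{L^2}\|q\|_{H^2},
\]
so $\|xq\|_{L^2}\lesssim t$ for $t\ge1$.

Define $\cP=\int(x^2q^2+6txh+9t^2h_2)\,dx$ and
\[
\cP_0=\|xq-3t(q_{xx}-q^3)\|_{L^2}^2+t^2\int(36q^2q_x^2+9q^6)\,dx .
\]
Expanding the square, we find $\cP=\cP_0+\cO(t^2\mu^{N-1})$, with equality if $g=0$. By \eqref{cons} and \eqref{h2},
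\begin{align*}
\dot\cP&=\int x(16F-4qf)+t\int(6f'q_x^2+36q^6-6f^2)+9t^2\frac d{dt}\int h_2\\
&=t\int(36q^2q_x^2+12q^6)+\cO(t^2\mu^{N-4})\le\frac4{3t}\cP_0+Ct^2\mu^{N-4}.
\end{align*}
Moreover, $t^2\mu^5\le5t^2\|q^3\|_{L^2}\|qq_x\|_{L^2}\lesssim\cP_0$. Since $\mu\to0$, for large $t$ we have $\cP_0=(1+\cO(\mu^{N-6}))\cP$ and
\[
\dot\cP\le\Big(\frac4{3t}+C\mu^{N-9}\Big)\cP .
\]
As $N-9\ge55$, Proposition \ref{decay} gives $\cP\lesssim t^{4/3}$. Hence $\mu^5\lesssim t^{-2/3}$.
\end{proof}

From now on we put $p(x,t)=\zeta(|x|/t^2)\,q(x,t)$ for $t\ge1$, with $\zeta$ as in the proof of Proposition \ref{key}, and we define $\cF$ by \eqref{forced}. Both functions are supported in $|x|\le2t^2$.

\begin{lemma}\label{trunc}
Given $n\in\mathbb N$, if $N$ is large enough in terms of $n$, then for $t\ge1$
\[
\|p(t)\|_{H^n}\lesssim1,\qquad\|\cF(t)\|_{H^n}+\|q(t)-p(t)\|_{H^n\cap L^1}\lesssim t^{-n}.
\]
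\end{lemma}

\begin{proof}
We first show by induction on $i\ge3$ that $\|q\|_{H^i}\lesssim1$ when $N$ is large in terms of $i$. The mKdV equation conserves a functional $\int((\partial_x^iq)^2+P_i)$, where $P_i$ is a polynomial in $q,\dots,\partial_x^{i-1}q$ whose monomials have $d\ge4$ factors and $2i+2-d$ derivatives \cite{MGK}. At most two factors in a monomial have order $i-1$, so $\int P_i$ is bounded by the induction hypothesis.

Along \eqref{eq}, only the forcing $g(q)_x$ changes this functional. Every resulting term contains a factor $g^{(l)}(q)=\cO(\mu^{N-i-1})$ with $l\le i+1$. We integrate by parts in $\int g'(q)\partial_x^iq\,\partial_x^{i+1}q$, and apply the Gagliardo-Nirenberg inequality with $\|q_x\|_{L^\infty}\lesssim1$ to the other terms. The time derivative of the functional is then $\cO\big(\mu^{N-i-1}(1+\|q\|_{H^i}^2)\big)$, and Proposition \ref{pc} closes the induction.

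By \eqref{cons} and weighted interpolation \cite{NP},
\[
\frac d{dt}\|\langle x\rangle^iq\|_{L^2}^2\lesssim\|\langle x\rangle^{i-1/2}q\|_{H^1}^2\lesssim\|\langle x\rangle^iq\|_{L^2}^{2-1/i}\|q\|_{H^{2i}}^{1/i},
\]
so $\|\langle x\rangle^iq\|_{L^2}\lesssim t^i$. Thus on $|x|\ge t^2$ the norms of $q$ in $L^2$, $L^1$ and $H^i$ are $\cO(t^{-i})$, $\cO(t^{1-i})$ and $\cO(t^{-i/2})$, respectively. With $i=2n+2$ this bounds $q-p$ and the terms of $\cF$ that come from the cutoff. The remaining term is bounded by $C\|g(q)_x\|_{H^n}\lesssim\mu^{N-n-1}$, which is $\cO(t^{-n})$ for large $N$.
\end{proof}

\subsection{Convergence of the scattering data}

\begin{proposition}\label{conv}
Let $m\ge2$ and let $N$ be large in terms of $m$. There is $r_\infty\in H^{m,m}(\R)$ such that the reflection coefficient of $p(t)$ satisfies
\[
\sup_{t\ge1}\|r(t)\|_{L^\infty(\R)}<1,\qquad\|r(k,t)e^{-8ik^3t}-r_\infty(k)\|_{H^{m,m}}\lesssim t^{-m}.
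\]
\end{proposition}

\begin{proof}
We use Lemma \ref{trunc} with $n=3m+8$. Let $0<\eta=\im k\le1$. Since $p$ is bounded, Lemma \ref{jost} gives $|\psi_2|^2-|\psi_1|^2\gtrsim\eta|\psi|^2$. Therefore
\begin{equation}\label{green}
|a|\ge|\varphi_1|\big(|\psi_2|-|\psi_1|\big)\gtrsim\eta|\varphi||\psi|\ge\eta e^{-\eta x}|\psi| .
\end{equation}
By \eqref{rt} it follows that
\begin{equation}\label{loga}
\big|\partial_t\log|a|\big|\lesssim\eta^{-1}\|\cF\|_{L^1}\lesssim\eta^{-1}t^{1-n}.
\end{equation}

For $|x|\le2t^2$, the functions $a$ and $\psi(x)$ are entire in $k$, of exponential type at most $8t^2$, and bounded on horizontal lines. For such a function, the suprema over two horizontal lines at distance $\eta$ differ by a factor of at most $e^{8t^2\eta}$. By Bernstein's inequality, each $k$-derivative increases the supremum by a factor of at most $8t^2$; see \cite{Boas} for both facts.

For $1\le t_1\le t\le2t_1$, we integrate \eqref{loga} with $\eta=t_1^{-3}$ and pass to the real line at both endpoints. This gives
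\[
\log\|a(t)\|_{L^\infty(\R)}\le\log\|a(t_1)\|_{L^\infty(\R)}+C/t_1 .
\]
Summing over dyadic $t_1$, we see that $a$ is bounded uniformly in $t$. Since $|r|^2=1-|a|^{-2}$, the first assertion follows. Now \eqref{green} with $\eta=t^{-3}$ yields
\[
|\partial_k^i\psi|\lesssim t^{3+2i},\qquad|\partial_k^ia|\lesssim t^{2i},\qquad|a|\ge1\qquad(k\in\R,\ |x|\le2t^2).
\]

To gain decay in $k$, note that \eqref{sq} implies, for $l=1,2$,
\[
\int\cF\psi_l^2\,dx=\frac{(-1)^l}{2ik}\int\Big(\cF_x\psi_l^2+2p\Big(\int_x^\infty p\cF\,dy\Big)(\psi_1^2+\psi_2^2)\Big)dx .
\]
The new coefficients are supported in $|x|\le2t^2$ and are $\cO(t^{-n})$ in $H^{n-1}$. For $|k|\ge1$ we apply this identity $2m+1$ times. The result is
\[
\Big|\partial_k^i\int\cF\psi_l^2\,dx\Big|\lesssim t^{7+2i-n}\langle k\rangle^{-2m-1},\qquad0\le i\le m .
\]
By \eqref{rt}, $\|\partial_t(re^{-8ik^3t})\|_{H^{m,m}}\lesssim t^{7+2m-n}=t^{-m-1}$. Integration in time completes the proof.
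\end{proof}

\subsection{Asymptotics on the whole line}

We use two standard facts about inverse scattering on the real line; see \cite{Zhou,DZ03}, and \cite{ChenLiu} for the mKdV flow.
\begin{itemize}
\item[(i)] For $m\ge2$, the map $p\mapsto r$ is a bijection from the real functions in $H^{m,m}$ onto the set of $r\in H^{m,m}$ with $\|r\|_{L^\infty}<1$ and $r(-k)=\overline{r(k)}$. Under the mKdV flow, $r$ is multiplied by $e^{8ik^3t}$.
\item[(ii)] The potential is recovered by
\[
p(x)=\frac1\pi\int_\R r(k)e^{2ikx}\big(I+(1-\mathcal C_r)^{-1}\mathcal C_rI\big)_{11}\,dk .
\]
The Beals-Coifman operator $\mathcal C_r$ is real-linear in $r$. It satisfies $\|\mathcal C_r\|_{L^2\to L^2}\le\|r\|_{L^\infty}$ and $\|\mathcal C_rI\|_{L^2}\lesssim\|r\|_{L^2}$, uniformly in $x$.
\end{itemize}

\begin{theorem}\label{th2}
For each integer $m\ge2$ there is an integer $N$, depending only on $m$, with the following property. Let $f$ satisfy \eqref{H1} and $f(q)=2q^3+\cO(q^N)$, and let $q$ solve \eqref{eq} with real Schwartz data of any size. Then there is a solution $\tilde q$ of
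\[
\tilde q_t-6\tilde q^2\tilde q_x+\tilde q_{xxx}=0,\qquad\tilde q(\cdot,0)\in H^{m,m}(\R),\qquad\int\tilde q(x,0)\,dx=\int q_0\,dx,
\]
such that
\[
\|q(t)-\tilde q(t)\|_{L^\infty(\R)}\le Ct^{-m},\qquad t\ge1 .
\]
\end{theorem}

\begin{proof}
The function $r_\infty$ of Proposition \ref{conv} satisfies the conditions in (i). Let $\tilde q$ be the mKdV solution with reflection coefficient $r_\infty e^{8ik^3t}$. By Lemma \ref{trunc},
\[
r_\infty(0)=\lim_{t\to\infty}\tanh\int p(x,t)\,dx=\tanh\alpha,
\]
so $\int\tilde q(x,0)\,dx=\alpha$.

The functions $r(t)$ and $r_\infty e^{8ik^3t}$ are bounded in $L^2$, and their moduli are bounded by a constant less than one. The resolvent identity in (ii) therefore gives
\[
\|p(t)-\tilde q(t)\|_{L^\infty}\lesssim\|r(t)-r_\infty e^{8ik^3t}\|_{L^1\cap L^\infty}\lesssim t^{-m}.
\]
Finally, $\|q(t)-p(t)\|_{L^\infty}\lesssim t^{-m}$ by Lemma \ref{trunc}.
\end{proof}

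\begin{remark}
By Theorem \ref{th2}, the asymptotic formulas of Deift and Zhou \cite{DZ93}, in the form proved for $H^{2,2}$ data in \cite{ChenLiu}, hold for $q$ in every region, with an additional error $\cO(t^{-m})$. For example, let $k_0=\sqrt{-x/(12t)}$ lie in a compact subset of $(0,\infty)$, and put $\nu=-\frac1{2\pi}\log(1-|r_\infty(k_0)|^2)$. Then
\[
q(x,t)=\Big(\frac{\nu}{3tk_0}\Big)^{1/2}\cos\big(16tk_0^3-\nu\log(192tk_0^3)+\phi(k_0)\big)+o(t^{-1/2}),
\]
where the phase $\phi$ is determined by $r_\infty$ as in \cite{DZ93}.
\end{remark}

\appendix
\section{Painlev\'e II Model RH Problem}\label{app}

For $-1<\kappa<1$, the problem \eqref{PII} has a unique solution $u_\kappa$, which is real and smooth on $\R$ \cite{HM}. We use the following known facts \cite{DZ95,FIKN,CL}. RH problem \ref{rhp} with $x=s\in\R$ and $r(k)=\kappa e^{8ik^3/3}$ has a unique solution $M^P(k;s)$, and
\begin{itemize}
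\item $\det M^P=1$, and $M^P$ is bounded uniformly in $k$, $s\ge-C_0$ and $\kappa$ in compact subsets of $(-1,1)$;
\item $\Psi=M^Pe^{iks\sigma_3}$ satisfies $\Psi_s=(ik\sigma_3+u_\kappa(s)\sigma_1)\Psi$;
\item $u_\kappa$ and $u_\kappa'$ are continuous in $(\kappa,s)$, and as $s\to+\infty$ we have $M^P\to I$ and $|u_\kappa|+|u_\kappa'|=\cO(e^{-s^{3/2}/2})$, locally uniformly in $\kappa$.
\end{itemize}
In these references the jumps lie on the rays $\arg k=\pm\pi/6,\pm5\pi/6$. Our form is obtained by a constant conjugation and by moving the upper pair of rays to $\R+i$ and the lower pair to $\R-i$. This is allowed because the off-diagonal entries of the jumps are entire and decay at infinity in the regions swept out. Solving the equation for $\Psi$ at $k=0$, we obtain
\begin{equation}\label{MP0}
M^P(0;s)=\exp\Big(-\sigma_1\int_s^\infty u_\kappa(x)\,dx\Big).
\end{equation}

\begin{thebibliography}{99}

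\bibitem{Kato} T. Kato, On the Cauchy problem for the (generalized) Korteweg-de Vries equation, Adv. Math. Suppl. Stud., 8 (1983), 93--128.

\bibitem{SA} H. Segur, M. J. Ablowitz, Asymptotic solutions of nonlinear evolution equations and a Painlev\'e transcendent, Physica D, 3 (1981), 165--184.

\bibitem{DZ93} P. Deift, X. Zhou, A steepest descent method for oscillatory Riemann-Hilbert problems. Asymptotics for the MKdV equation, Ann. Math., 137 (1993), 295--368.

\bibitem{CL} C. Charlier, J. Lenells, Airy and Painlev\'e asymptotics for the mKdV equation, J. Lond. Math. Soc., 101 (2020), 194--225.

\bibitem{ChenLiu} G. Chen, J. Liu, Long-time asymptotics of the modified KdV equation in weighted Sobolev spaces, Forum Math. Sigma, 10 (2022), e66.

\bibitem{HZ} L. Huang, L. Zhang, Higher order Airy and Painlev\'e asymptotics for the mKdV hierarchy, SIAM J. Math. Anal., 54 (2022), 5291--5334.

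\bibitem{WXF} Z. Wang, T. Xu, E. Fan, Painlev\'e transcendents in the defocusing mKdV equation with non-zero boundary conditions, arXiv:2306.07073.

\bibitem{FWZ} E. Fan, Z. Wang, Y. Zhang, Painlev\'e XXXIV asymptotics for the defocusing mKdV equation with step-like initial data in transition regions, arXiv:2606.15747.

\bibitem{FLY} E. Fan, Y. Li, Y. Yang, Long-time asymptotic behavior of the defocusing mKdV equation with a finite-genus algebro-geometric background, arXiv:2611.38413.

\bibitem{HN} N. Hayashi, P. I. Naumkin, Large time behavior of solutions for the modified Korteweg-de Vries equation, Int. Math. Res. Not., 1999 (1999), 395--418.

\bibitem{GPR} P. Germain, F. Pusateri, F. Rousset, Asymptotic stability of solitons for mKdV, Adv. Math., 299 (2016), 272--330.

\bibitem{HG} B. Harrop-Griffiths, Long time behavior of solutions to the mKdV, Commun. Partial Differ. Equ., 41 (2016), 282--317.

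\bibitem{DZ02} P. Deift, X. Zhou, Perturbation theory for infinite-dimensional integrable systems on the line. A case study, Acta Math., 188 (2002), 163--262.

\bibitem{Dodson} B. Dodson, Global well-posedness and scattering for the defocusing, mass-critical generalized KdV equation, Ann. PDE, 3 (2017), Art. 5.

\bibitem{FLPV} L. G. Farah, F. Linares, A. Pastor, N. Visciglia, Large data scattering for the defocusing supercritical generalized KdV equation, Commun. Partial Differ. Equ., 43 (2018), 118--157.

\bibitem{Dub} B. Dubrovin, On Hamiltonian perturbations of hyperbolic systems of conservation laws, II: universality of critical behaviour, Commun. Math. Phys., 267 (2006), 117--139.

\bibitem{Tao} T. Tao, Two remarks on the generalised Korteweg-de Vries equation, Discrete Contin. Dyn. Syst., 18 (2007), 1--14.

\bibitem{GV} J. Ginibre, G. Velo, On a class of nonlinear Schr\"odinger equations. II. Scattering theory, general case, J. Funct. Anal., 32 (1979), 33--71.

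\bibitem{Keller} J. B. Keller, On solutions of $\Delta u=f(u)$, Commun. Pure Appl. Math., 10 (1957), 503--510.

\bibitem{MGK} R. M. Miura, C. S. Gardner, M. D. Kruskal, Korteweg-de Vries equation and generalizations. II. Existence of conservation laws and constants of motion, J. Math. Phys., 9 (1968), 1204--1209.

\bibitem{NP} J. Nahas, G. Ponce, On the persistent properties of solutions to semi-linear Schr\"odinger equation, Commun. Partial Differ. Equ., 34 (2009), 1208--1227.

\bibitem{Boas} R. P. Boas, Entire Functions, Academic Press, New York, 1954.

\bibitem{Zhou} X. Zhou, $L^2$-Sobolev space bijectivity of the scattering and inverse scattering transforms, Commun. Pure Appl. Math., 51 (1998), 697--731.

\bibitem{DZ03} P. Deift, X. Zhou, Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space, Commun. Pure Appl. Math., 56 (2003), 1029--1077.

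\bibitem{HM} S. P. Hastings, J. B. McLeod, A boundary value problem associated with the second Painlev\'e transcendent and the Korteweg-de Vries equation, Arch. Ration. Mech. Anal., 73 (1980), 31--51.

\bibitem{DZ95} P. Deift, X. Zhou, Asymptotics for the Painlev\'e II equation, Commun. Pure Appl. Math., 48 (1995), 277--337.

\bibitem{FIKN} A. S. Fokas, A. R. Its, A. A. Kapaev, V. Yu. Novokshenov, Painlev\'e Transcendents: The Riemann-Hilbert Approach, Math. Surveys Monogr., 128, American Mathematical Society, Providence, RI, 2006.

\end{thebibliography}
\end{document}
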